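\documentclass[10pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,amsfonts}
\usepackage[american]{babel}
\usepackage{cite}
\usepackage{url}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\NU}[1]{\mathrm{V}(#1)}
\newcommand{\gen}[1]{\langle{#1}\rangle}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\paug}[2]{\varepsilon_{#1}(#2)}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\tH}{\widehat{\mathrm{H}}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\sEnd}{\underline{\mathrm{End}}}
\newcommand{\Hom}{\mathrm{Hom}}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Finite $p$-groups of units and abelian Sylow subgroups]
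{Finite $p$-groups of units in the integral group rings of groups
with abelian Sylow $p$-subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $G$ be a finite group, $p$ a prime, and $\NU{\ZZ G}$ the group of
units of augmentation $1$ in $\ZZ G$. We prove, without the
classification of the finite simple groups, that if $G$ has abelian Sylow
$p$-subgroups, then every finite $p$-subgroup of $\NU{\ZZ G}$ is abelian
and embeds in $G$. Using the classification, we also prove that for
$p\geq 5$ and arbitrary $G$, the nonabelian group of order $p^{3}$ and
exponent $p$ embeds in $\NU{\ZZ G}$ only if it embeds in $G$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A question going back to G.~Higman's thesis of 1940 asks whether, for a
finite group $G$, each finite subgroup $H$ of $\NU{\ZZ G}$, the group of
units of augmentation $1$ in the integral group ring, can be embedded in
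$G$. The order and the exponent of $H$ divide those of $G$
(see \cite[Lemma~(37.3)]{Seh:93} and \cite{CoLi:65}), and the answer is
yes for nilpotent $G$ by the work of Weiss \cite{Wei:88,Wei:91}. In
general it is no, by Hertweck's counterexample to the isomorphism problem
\cite{Her:01}. The subject is surveyed in \cite{MaRi:19}.

For $p$-groups $H$, one would like to draw conclusions from the structure
of a Sylow $p$-subgroup $P$ of $G$ alone, and the first case to consider
is that of abelian $P$. Here $H$ is known to embed in $P$ when $P$ is
cyclic \cite{Ki:07,Her:08}, when $G$ is solvable or, more generally,
$p$-constrained \cite{DoJu:96,BaKi:11}, and when $p=2$ \cite{Ki:15}. For
$P\cong C_{p}\times C_{p}$, order and exponent suffice. These results are
collected in \cite[\S\,2]{KiMa:17}. For odd $p$ it has remained open
whether $H$ must even be abelian, as B\"achle and Margolis point out in
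\cite{BaMa:15}. Their paper settles the groups $\mathrm{PSL}(2,p^{3})$,
and already this case takes a long calculation with characters.

One may also fix $H$ and let $G$ vary. Kimmerle's subgroup isomorphism
problem asks for the finite groups $H$ which embed in $G$ whenever they
embed in $\NU{\ZZ G}$. The examples listed in \cite[\S\,2]{MaRi:19} are
the cyclic groups of prime power order \cite{CoLi:65}, the groups
$C_{p}\times C_{p}$ \cite{Ki:07,Her:08}, and $C_{4}\times C_{2}$
\cite{Mar:17}. We know of no nonabelian example in the literature; for
recent results under restrictions on $G$, see \cite{PaRiVe:25}.

In \S\,\ref{sec:abelian}, the problem for abelian Sylow subgroups is
solved: \emph{if $P$ is abelian, then every finite $p$-subgroup of
$\NU{\ZZ G}$ is isomorphic to a subgroup of $P$} (Theorem~\ref{thm:A}).
The guiding idea is the one that Hertweck, H\"ofert and Kimmerle
\cite{HHK:09}, following \cite{Her:08}, applied to $2$-groups of units in
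$\ZZ[\mathrm{PSL}(2,q)]$. One first determines enough about the
individual elements of a group of units. Then one restricts a well chosen
character of $G$ to the whole group and uses that multiplicities are
integers. With suitable generalized characters, this bounds the
invariants of an abelian $H$ by those of $P$.

To see that $H$ is abelian, we restrict lattices as well as characters.
This is prepared in \S\,\ref{sec:order-p}. For a unit $z$ of order $p$,
we interpret the partial augmentations of $z$ as multiplicities of direct
summands in certain lattices, and from these lattices we construct an
analogue of the Brauer homomorphism, defined on the centralizer of $z$ in
$\ZZ G$. We use the double action on the group ring and Weiss's criterion
for permutation lattices \cite{Wei:88}. The way in which the lattices are
split is adapted from Carlson's connectedness theorem for support
varieties \cite{Car:84}, and from Benson's treatment of modules whose
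variety is a line \cite{Ben:94}.

In \S\,\ref{sec:extraspecial}, the same lattices yield nonabelian
solutions of the subgroup isomorphism problem: \emph{for $p\geq 5$ and
any finite group $G$, if $\NU{\ZZ G}$ contains a nonabelian group of
order $p^{3}$ and exponent $p$, then so does $G$} (Theorem~\ref{thm:B}).
Only this section depends on the classification of the finite simple
groups, mainly through the work of Flores and Foote \cite{FlFo:09} on
strongly closed subgroups.

\section{Centralizers of units of order $p$ in $\ZZ G$}
\label{sec:order-p}

Let $p$ be a prime and $R$ the ring of $p$-adic integers. For a finite
group $X$, an $X$-lattice $M$ is an $RX$-module which is free of finite
rank over $R$, and $\chi_{M}$ denotes its character. The $p$-part of a
group element $y$ is written $y_{p}$. The character of a projective
lattice vanishes at $y$ if $y_{p}\neq 1$.

Our reference for cohomology is \cite{Ben:91}. Tate cohomology $\tH^{n}$
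will be needed for $n\geq 0$ only. The stable endomorphism ring
$\sEnd_{X}(M)=\tH^{0}(X,\End_{R}(M))$ is the quotient of $\End_{RX}(M)$
by the ideal of maps which factor through a projective lattice. It is a
finite ring. If $Y$ is normal in $X$, the character of the fixed point
lattice $M^{Y}$ is obtained by averaging $\chi_{M}$ over the cosets of
$Y$, and $M^{Y}$ is projective over $X/Y$ when $M$ is projective over
$X$. When $M$ is projective over $Y$, inflation gives isomorphisms
\begin{equation}\label{eq:inf}
\tH^{n}(X/Y,M^{Y})\cong\tH^{n}(X,M)\qquad(n\geq 0),
\end{equation}
compatible with multiplication by $\HH^{*}(X/Y,R)$. For $n>0$ this
follows from the Lyndon--Hochschild--Serre spectral sequence, and for
$n=0$ from $M^{Y}=(\sum_{y\in Y}y)M$.

Let $F$ be an algebraic closure of $\FF_{p}$. For an elementary abelian
$p$-group $E$, the variety $V_{E}$ of $\HH^{*}(E,F)$ is identified with
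the vector space $F\otimes_{\FF_{p}}E$. For an $E$-lattice $M$, let
$V_{E}(M)\subseteq V_{E}$ be the support variety of $F\otimes_{R}M$. We
have $V_{E}(\Hom_{R}(M,M'))\subseteq V_{E}(M)\cap V_{E}(M')$, and an
$X$-lattice $M$ is projective if $V_{E}(M)\subseteq\{0\}$ for all
elementary abelian $p$-subgroups $E$ of $X$ (see
\cite[Vol.~II, Chapter~5]{Ben:91}; a lattice is projective if its
reduction modulo $p$ is).

Weiss's criterion, Theorem~2 of \cite{Wei:88}, reads as follows.

\begin{theorem}\label{thm:weiss}
Let $X$ be a finite $p$-group, $Y$ a normal subgroup and $M$ an
$X$-lattice. If $M$ is free over $RY$ and $M^{Y}$ is a permutation
lattice for $X/Y$, then $M$ is a permutation lattice for $X$.
\end{theorem}

For the next three lemmas, let $G$ be a finite group, $\gen{z}$ a group
of order $p$, and $M$ a lattice for $\Gamma=\gen{z}\times G$ which is
projective over $G$. Fix an element $g$ of order $p$ in $G$ and set
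\[ C=\mathrm{C}_{G}(g),\qquad \Delta=\gen{(z,g)},\qquad
\Gamma_{g}=\gen{z}\times C. \]
Then $\Gamma_{g}$ is both the centralizer and the normalizer of $\Delta$
in $\Gamma$. We write $\omega$ for a generator of $\HH^{2}(\gen{z},R)$,
and also for its inflations to $\Gamma$ and $\Gamma_{g}$. Its restriction
to $\Delta$ generates $\HH^{2}(\Delta,R)$.

\begin{lemma}\label{lem:split}
There is a decomposition $M=M_{g}\oplus M'$ of $\Gamma_{g}$-lattices with
the following properties.
\begin{enumerate}
\item[(i)] The projection onto $M_{g}$ has central image in
$\sEnd_{\Gamma_{g}}(M)$.
\item[(ii)] $M'$ is projective over $\Delta$.
\item[(iii)] If $\zeta\in\HH^{2d}(\Gamma_{g},R)$, $d>0$, restricts to
zero on $\Delta$, then the image of $\zeta$ in
$\HH^{*}(\Gamma_{g},\End_{R}(M_{g}))$ is nilpotent.
\item[(iv)] $V_{E}(M_{g})\subseteq V_{E\cap\Delta}$ for each elementary
abelian $p$-subgroup $E$ of $\Gamma_{g}$.
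\item[(v)] For $y\in C$, the value $\chi_{M_{g}}(z,y)$ is $\chi_{M}(z,y)$
if $y_{p}=g$, and is $0$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $\Lambda^{n}=\tH^{n}(\Gamma_{g},\End_{R}(M))$. The lattice
$\End_{R}(M)$ is projective over $C$. By \eqref{eq:inf} and the
periodicity of the cohomology of $\gen{z}$, multiplication by $\omega$ is
a bijection $\Lambda^{n}\rightarrow\Lambda^{n+2}$ for all $n\geq 0$. So
for $\zeta\in\HH^{2d}(\Gamma_{g},R)$, $d>0$, there is a unique
$\tilde{\zeta}\in\Lambda^{0}$ with
$\omega^{d}\tilde{\zeta}=\zeta\cdot\mathrm{id}_{M}$. The images of
$\zeta$ and $\omega$ commute with $\Lambda^{0}$, so $\tilde{\zeta}$ lies
in the center of $\Lambda^{0}$. Let $I$ be the ideal of the center
generated by those $\tilde{\zeta}$ for which $\zeta$ restricts to zero on
$\Delta$. A finite commutative ring is a product of local rings, so there
is a central idempotent $e$ of $\Lambda^{0}$ such that $eI$ is nilpotent
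and $1-e\in I$. As $R$ is complete, $e$ lifts to an idempotent of
$\End_{R\Gamma_{g}}(M)$. Let $M_{g}$ be its image and $M'$ its kernel.
Then (i) and (iii) hold by construction.

Multiplication by $\omega$ is also bijective on the Tate cohomology of
$\Delta$. Hence the restriction map
$\Lambda^{0}\rightarrow\sEnd_{\Delta}(M)$ annihilates $I$, and in
particular $1-e$. This is (ii).

By (iii), the classes of positive even degree which are inflated from
$\HH^{*}(\Gamma_{g}/\Delta,R)$ vanish on $V_{E}(M_{g})$. By the
finiteness theorem of Evens, $\HH^{*}(E\Delta/\Delta,\FF_{p})$ is a
finitely generated module over the even part of
$\HH^{*}(\Gamma_{g}/\Delta,R)$, so the only common zero of these classes
in $V_{E\Delta/\Delta}$ is the origin. Thus $V_{E}(M_{g})$ lies in the
kernel of $V_{E}\rightarrow V_{E\Delta/\Delta}$, which is
$V_{E\cap\Delta}$. This is (iv).

Finally let $y\in C$. The Sylow $p$-subgroup of $\gen{(z,y)}$ is
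$Q=\gen{(z,y_{p})}\neq 1$. If $y_{p}=g$, then $Q=\Delta$, so $M'$ is
projective over $\gen{(z,y)}$ and $\chi_{M'}(z,y)=0$. Otherwise
$Q\neq\Delta$, and then $Q\cap\Delta=1$ because $(z,g)$ is not a $p$th
power in $\Gamma$. In this case $M_{g}$ is projective over $\gen{(z,y)}$
by (iv), and $\chi_{M_{g}}(z,y)=0$.
\end{proof}

The cohomology of the summand $M_{g}$ can be seen in that of the whole
group $\Gamma$.

\begin{lemma}\label{lem:transfer}
The inclusion $M_{g}\subseteq M$, followed by the transfer, gives an
injective map $\tH^{n}(\Gamma_{g},M_{g})\rightarrow\tH^{n}(\Gamma,M)$ for
all $n\geq 0$.
\end{lemma}
\begin{proof}
Let $\pi\colon M\rightarrow M_{g}$ be the projection, and let
$\alpha\in\tH^{n}(\Gamma_{g},M_{g})$. By the Mackey formula,
\[ \pi_{*}\res^{\Gamma}_{\Gamma_{g}}\tr_{\Gamma_{g}}^{\Gamma}(\alpha)
=\sum_{s}\tr_{Y_{s}}^{\Gamma_{g}}(\pi_{s})_{*}\res_{Y_{s}}(s\alpha). \]
Here $s$ runs over representatives of the double cosets of $\Gamma_{g}$
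in $\Gamma$, the class $s\alpha$ lies in
$\tH^{n}(s\Gamma_{g}s^{-1},sM_{g})$, the group $Y_{s}$ is
$\Gamma_{g}\cap s\Gamma_{g}s^{-1}$, and
$\pi_{s}\colon sM_{g}\rightarrow M_{g}$ is the $RY_{s}$-homomorphism
obtained by restricting $\pi$. The trivial double coset contributes
$\alpha$. If $s\notin\Gamma_{g}$, then $s\Delta s^{-1}\cap\Delta=1$. For
an elementary abelian $p$-subgroup $E$ of $Y_{s}$,
Lemma~\ref{lem:split}(iv) then gives
\[ V_{E}(sM_{g})\cap V_{E}(M_{g})\subseteq
V_{E\cap s\Delta s^{-1}}\cap V_{E\cap\Delta}=\{0\}. \]
So $\Hom_{R}(sM_{g},M_{g})$ is projective over $Y_{s}$. Hence $\pi_{s}$
factors through a projective lattice and induces zero on Tate cohomology.
The sum is therefore $\alpha$.
\end{proof}

This turns a sum of character values into a multiplicity.

\begin{lemma}\label{lem:mult}
Suppose that $z$ acts trivially on $M^{G}$. Then the $\gen{z}$-lattice
$M_{g}^{C}$ is the direct sum of a free lattice and of
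\[ m_{g}=\frac{1}{\abs{C}}\sum_{y\in C,\;y_{p}=g}\chi_{M}(z,y) \]
copies of the trivial lattice $R$. In particular, $m_{g}$ is a
nonnegative integer, and $\tH^{0}(\Gamma_{g},M_{g})$ has order
$p^{m_{g}}$.
\end{lemma}
\begin{proof}
By \eqref{eq:inf}, $\HH^{1}(\Gamma,M)\cong\HH^{1}(\gen{z},M^{G})=0$. So
$\HH^{1}(\gen{z},M_{g}^{C})\cong\HH^{1}(\Gamma_{g},M_{g})=0$ by
Lemma~\ref{lem:transfer}. The indecomposable $\gen{z}$-lattices are $R$,
$R\gen{z}$ and the augmentation ideal of $R\gen{z}$, and the last one has
nonzero first cohomology. Thus only the first two occur in $M_{g}^{C}$,
and the multiplicity of $R$ is the trace of $z$ on $M_{g}^{C}$. This
trace is $m_{g}$ by Lemma~\ref{lem:split}(v). The last assertion follows
from \eqref{eq:inf}.
\end{proof}

We turn to units. For $u\in\ZZ G$ and $y\in G$, the partial augmentation
$\paug{y}{u}$ is the sum of the coefficients of $u$ over the conjugacy
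class of $y$. Let $u\neq 1$ be a torsion element of $\NU{\ZZ G}$. Then
$\paug{1}{u}=0$ by the Berman--Higman theorem
\cite[Proposition~(1.4)]{Seh:93}, and $\paug{y}{u}=0$ unless the order of
$y$ divides the order of $u$ (see \cite[\S\,2]{Her:07} or
\cite[\S\,2]{MaRi:19}). For a finite subgroup $H$ of $\NU{\ZZ G}$, the
double action $(h,y)\cdot m=hmy^{-1}$ makes $RG$ a lattice for
$H\times G$. It is free over $G$, and its character is
\begin{equation}\label{eq:char}
\chi_{RG}(h,y)=\abs{\mathrm{C}_{G}(y)}\,\paug{y}{h}.
\end{equation}

If $z$ is an element of $G$, the following proposition holds with $g=z$,
the map $\beta$ being induced by the Brauer homomorphism.

\begin{proposition}\label{prop:brauer}
Let $G$ be a finite group and $z\in\NU{\ZZ G}$ of order $p$. Then there
is an element $g$ of order $p$ in $G$ such that the following hold.
\begin{enumerate}
\item[(a)] $\paug{g}{z}=1$, and $\paug{y}{z}=0$ if $y$ is not conjugate
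to $g$.
\item[(b)] Let $C=\mathrm{C}_{G}(g)$ and $\bar{C}=C/\mathrm{O}^{p}(C)$.
There is a unital ring homomorphism $\beta$ from the centralizer of $z$
in $\ZZ G$ to $\FF_{p}\bar{C}$ with $\beta(z)=\bar{g}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $M=RG$ with the double action of $\gen{z}\times G$. The lattice
$M^{G}$ is spanned by the sum of the elements of $G$, and $z$ fixes this
sum because it has augmentation $1$. The partial augmentations of $z$
vanish outside the classes of elements of order $p$. So \eqref{eq:char}
shows that $m_{g}=\paug{g}{z}$ for each $g$ of order $p$. By
Lemma~\ref{lem:mult} these integers are nonnegative, and their sum over
the classes is $1$. Hence there is an element $g$ satisfying (a).

With this $g$, set $D=\mathrm{O}^{p}(C)$ and $L=M_{g}^{D}$. This is a
lattice for the $p$-group $X=\gen{z}\times\bar{C}$. It is projective,
hence free, over $\bar{C}$, and $L^{\bar{C}}=M_{g}^{C}$ is a permutation
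lattice by Lemma~\ref{lem:mult}. By Theorem~\ref{thm:weiss}, $L$ has a
basis which is permuted by $X$. The $\bar{C}$-orbits on it are regular,
and their sums form a basis of $L^{\bar{C}}$. Since $m_{g}=1$, exactly
one $\bar{C}$-orbit is stable under $z$. If $L_{0}$ is its span, then $L$
is the direct sum of $L_{0}$ and a free $RX$-lattice. By (a),
\eqref{eq:char} and Lemma~\ref{lem:split}(v),
\[ \chi_{L_{0}}(z,\bar{g})=\chi_{L}(z,\bar{g})
=\frac{1}{\abs{D}}\sum_{y\in gD}\chi_{M_{g}}(z,y)=\abs{\bar{C}}, \]
so $(z,\bar{g})$ acts trivially on $L_{0}$. We may thus identify $L_{0}$
with $R\bar{C}$, the action being $(z^{i},c)\cdot m=\bar{g}^{i}mc^{-1}$.
Then $\End_{RX}(L_{0})=R\bar{C}$, acting by left multiplication. An
endomorphism which factors through a projective lattice has the form
$\sum_{x\in X}x\varphi x^{-1}$ with $\varphi\in\End_{R}(L_{0})$. It is
divisible by $p$, as $(z,\bar{g})$ acts trivially. So $\sEnd_{X}(L_{0})$
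maps onto $\FF_{p}\bar{C}$.

The centralizer of $z$ in $\ZZ G$ acts on $M$ by left multiplication, and
this action commutes with $\Gamma$. Let $\beta$ be the resulting
homomorphism to $\sEnd_{\Gamma_{g}}(M)$, followed by
\[ \sEnd_{\Gamma_{g}}(M)\longrightarrow\sEnd_{\Gamma_{g}}(M_{g})
\longrightarrow\sEnd_{X}(L)\cong\sEnd_{X}(L_{0})
\longrightarrow\FF_{p}\bar{C}. \]
The first arrow is compression to the summand $M_{g}$. It is a ring
homomorphism by Lemma~\ref{lem:split}(i). The second is restriction to
$D$-fixed points. It is well defined since the $D$-fixed points of a
projective $\Gamma_{g}$-lattice are projective over $X$. The image of $z$
in each of the stable endomorphism rings is the action of the central
element $(z,1)$, so $\beta(z)=\bar{g}$.
\end{proof}

\section{Finite $p$-groups of units for groups with abelian
Sylow $p$-subgroups}\label{sec:abelian}

In this section, $G$ is a finite group with an abelian Sylow $p$-subgroup
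$P$. By a classical transfer argument, no central element of order $p$ in
a subgroup of $G$ lies in the commutator subgroup of that subgroup. This
property passes to the unit group.

\begin{lemma}\label{lem:center}
Let $U$ be a subgroup of $\NU{\ZZ G}$, finite or not, and let $z$ be a
central element of order $p$ in $U$. Then $z\notin[U,U]$.
\end{lemma}
\begin{proof}
Let $g$, $C$ and $\beta$ be as in Proposition~\ref{prop:brauer}.
Replacing $P$ by a conjugate, we have $g\in P$, and so $P\leq C$. The
group $\bar{C}$ is a quotient of $P$, hence abelian. The transfer
$C\rightarrow P$ sends the central element $g$ to $g^{\abs{C:P}}\neq 1$,
so $\bar{g}\neq 1$. Thus $\beta$ maps $U$ to the unit group of a
commutative ring, and $\beta(z)\neq 1$.
\end{proof}

Next comes the restriction of characters, in the manner of \cite{HHK:09}.

\begin{lemma}\label{lem:order}
Let $A$ be a characteristic subgroup of $P$, and let $E$ be a finite
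$p$-subgroup of $\NU{\ZZ G}$. Suppose that for $1\neq u\in E$ we have
$\paug{y}{u}=0$ unless $y$ is conjugate to a nontrivial element of $A$.
Then $\abs{E}\leq\abs{A}$.
\end{lemma}
\begin{proof}
Extend each linear character of $A$ to $P$, and let $\psi_{0}$ be the sum
of the chosen extensions. Let $W=\mathrm{N}_{G}(P)/P$ and
$\psi=\sum_{w\in W}\psi_{0}^{w}$. The restriction of $\psi$ to $A$ is
$\abs{W}$ times the regular character. By Burnside's fusion theorem,
elements of $P$ which are conjugate in $G$ are conjugate under $W$. So we
can define a class function $\theta$ on $G$ by $\theta(y)=\psi(y')$,
where $y'\in P$ is conjugate to $y_{p}$. On a nilpotent subgroup of $G$,
the function $\theta$ is a character inflated from the Sylow
$p$-subgroup. By Brauer's characterization of characters, $\theta$ is a
generalized character of $G$.

Extend $\theta$ linearly to $\CC G$. Its restriction $\theta_{E}$ to $E$
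is a generalized character of $E$, which by hypothesis vanishes on the
nontrivial elements. Hence
\[ \gen{\theta_{E},1_{E}}=\frac{\theta(1)}{\abs{E}}
=\frac{\abs{W}\abs{A}}{\abs{E}} \]
is an integer. As $p$ does not divide $\abs{W}$, the lemma follows.
\end{proof}

The two lemmas combine to give our main result.

\begin{theorem}\label{thm:A}
Let $G$ be a finite group with an abelian Sylow $p$-subgroup $P$. Then
every finite $p$-subgroup $H$ of $\NU{\ZZ G}$ is isomorphic to a subgroup
of $P$.
\end{theorem}
\begin{proof}
A nontrivial normal subgroup of $H$ contains a central element of order
$p$. So $[H,H]=1$ by Lemma~\ref{lem:center}.

For a finite abelian $p$-group $X$ and $k\geq 0$, let $X_{k}$ be the
subgroup of those $p^{k}$th powers in $X$ whose order divides $p$. The
rank of $X_{k}$ is the number of factors of order greater than $p^{k}$ in
a decomposition of $X$ into cyclic groups. Hence $H$ embeds in $P$
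provided that $\abs{H_{k}}\leq\abs{P_{k}}$ for all $k$.

Let $1\neq z\in H_{k}$, say $z=u^{p^{k}}$ with
$u=\sum_{y\in G}u_{y}y\in H$, and let $g$ be as in
Proposition~\ref{prop:brauer}(a). We use the familiar congruence
(cf.\ \cite{CoLi:65})
\[ z\equiv\sum_{y\in G}u_{y}\,y^{p^{k}}\pmod{p\ZZ G+[\ZZ G,\ZZ G]}, \]
where $[\ZZ G,\ZZ G]$ is the additive span of the Lie commutators. Since
$\paug{g}{z}=1$, there is $y\in G$ such that $y^{p^{k}}$ is conjugate to
$g$. This $y$ is a $p$-element, so $g$ is conjugate to a nontrivial
element of $P_{k}$. All other partial augmentations of $z$ vanish. Thus
Lemma~\ref{lem:order} applies with $A=P_{k}$ and $E=H_{k}$, and gives
$\abs{H_{k}}\leq\abs{P_{k}}$.
\end{proof}

Here are some cases covered by the theorem.

\begin{example}
If all Sylow subgroups of $G$ are abelian, then so are all Sylow
subgroups of each finite subgroup of $\NU{\ZZ G}$. If $G$ is the
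symmetric group of degree $n<p^{2}$, the finite $p$-subgroups of
$\NU{\ZZ G}$ are elementary abelian of rank at most $n/p$. If
$G=\mathrm{PSL}(2,p^{f})$, they are elementary abelian of rank at most
$f$. The last statement was asked for at the end of \cite{HHK:09} and
proved for $f=3$ in \cite{BaMa:15}.
\end{example}

\section{Nonabelian groups of units of order $p^{3}$ and exponent $p$}
\label{sec:extraspecial}

Now let $p$ be odd, let $H$ be the nonabelian group of order $p^{3}$ and
exponent $p$, and let $z$ generate its center. For a $p$-group $P$, the
subgroup generated by the elements of order $p$ is denoted by
$\Omega_{1}(P)$. We first record what the absence of $H$ means for a
finite group.

\begin{lemma}\label{lem:omega}
If a finite $p$-group $P$ has no subgroup isomorphic to $H$, then
$\Omega_{1}(P)$ is elementary abelian.
\end{lemma}
\begin{proof}
Otherwise choose noncommuting elements $u$ and $v$ of order $p$ such that
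$Q=\gen{u,v}$ has minimal order. The normal closure of $u$ in $Q$ is a
proper subgroup, so by minimality it is elementary abelian. The same
holds for $v$. The commutator $[u,v]$ lies in both normal closures, so it
has order $p$ and is central in $Q$. As $p$ is odd, $Q\cong H$.
\end{proof}

Such a group $P$ need not be abelian, so Theorem~\ref{thm:A} does not
suffice. We will reduce to finite groups $K$ with the following property.
\begin{itemize}
\item[$(*)$] There is a normal subgroup $N$ of index $1$ or $p$ in $K$,
with an abelian Sylow $p$-subgroup $S$, and $K=N\gen{a}$ for an element
$a$ which normalizes $S$ and centralizes $\Omega_{1}(S)$.
\end{itemize}
For these groups, a cohomology class takes over the role of the character
$\theta$ in Lemma~\ref{lem:order}.

\begin{lemma}\label{lem:class}
Let $K$ satisfy $(*)$, and let $g\in S$ have order $p$. Then there are
$d>0$, prime to $p$, and $\zeta\in\HH^{2d}(N,R)$ such that
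$\res_{\gen{g}}\zeta\neq 0$ and $b\zeta-\zeta\in p\HH^{2d}(N,R)$ for all
$b\in K$.
\end{lemma}
\begin{proof}
Identify $\HH^{2}(S,R)$ with $\Hom(S,\QQ/\ZZ)$. Choose $\lambda$ in this
group with $\lambda(g)\neq 0$. For each subgroup $Y\neq\gen{g}$ of order
$p$ in $S$, choose $\lambda_{Y}$ vanishing on $Y$ but not on $g$. Set
\[ \eta=\Bigl(\lambda^{j}\prod_{Y}\lambda_{Y}\Bigr)^{p-1}
\in\HH^{2d}(S,R),\qquad\zeta=\tr_{S}^{N}\eta, \]
where the products are cup products and $j\in\{1,2\}$ is chosen so that
$p$ does not divide $d$. Among the subgroups of order $p$ in $S$, the
class $\eta$ has nonzero restriction precisely to $\gen{g}$. Since $p-1$
divides $d$, the automorphisms of $\gen{g}$ act trivially on
$\HH^{2d}(\gen{g},R)$. So the Mackey formula gives
\[ \res_{\gen{g}}\zeta
=\abs{\mathrm{N}_{N}(\gen{g}):S}\,\res_{\gen{g}}\eta\neq 0. \]
For $\mu\in\Hom(S,\QQ/\ZZ)$, the difference $a\mu-\mu$ vanishes on
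$\Omega_{1}(S)$, so it is divisible by $p$. Hence $a\eta-\eta$ is
divisible by $p$, and so is its transfer $a\zeta-\zeta$. Finally, $N$
acts trivially on its own cohomology.
\end{proof}

The next lemma is stated for lattices, because we will have to pass to a
quotient of a normal subgroup of $G$.

\begin{lemma}\label{lem:vanish}
Let $K$ satisfy $(*)$. Let $M$ be a lattice for $H\times K$ which is
projective over $K$, with $H$ acting trivially on $M^{K}$. Suppose that
$\chi_{M}(z,y)$ is a nonnegative rational number for all $y\in K$. Then
$\chi_{M}(z,g)=0$ for each element $g$ of order $p$ in $K$.
\end{lemma}
\begin{proof}
Set $B=K/N$ and $L=M^{N}$. Then $L$ is free over $RB$, and $H$ acts
trivially on $L^{B}$. By Theorem~\ref{thm:weiss}, $L$ has a basis
permuted by $H\times B$. Each $B$-orbit on this basis is regular and
stable under $H$, so $H$ acts on it through a homomorphism
$H\rightarrow B$. In particular, $z$ acts trivially on $L$. If
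$g\notin N$, it follows that $\chi_{L}(z,gN)=0$. This value is the
average of the nonnegative numbers $\chi_{M}(z,y)$, $y\in gN$, so
$\chi_{M}(z,g)=0$.

We may therefore assume that $g\in S$. Take $\zeta$ and $d$ from
Lemma~\ref{lem:class}, and write $\zeta$ also for its inflation to
$E\times N$, for any $E\leq H$. By \eqref{eq:inf} we can identify
$\tH^{n}(E\times N,M)$ with $\tH^{n}(E,L)$. Let $\Gamma=\gen{z}\times N$.
Then $\tH^{0}(\Gamma,M)=L/pL$, and multiplication by $\omega^{d}$ maps
this group bijectively onto $\HH^{2d}(\Gamma,M)$. So there is a linear
map $T$ on $L/pL$ with
\[ \zeta v=\omega^{d}\,T(v)\qquad(v\in L/pL). \]
It commutes with $B$, since $\zeta$ is $K$-invariant modulo $p$.

We claim that $T$ is nilpotent. Let $J$ be the augmentation ideal of $RB$
and $\sigma\colon L\rightarrow L/JL$ the natural map. Note that $L/JL$ is
a lattice on which $H\times K$ acts trivially. Let $v$ be an element of
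the permutation basis. It is fixed by a subgroup $E$ of order $p^{2}$ in
$H$, which is normal and contains $z$. View $v$ as an element of
$\HH^{0}(E\times N,M)$ and consider
\[ w=\sigma_{*}(\zeta v)\in\HH^{2d}(E,L/JL). \]
For $h\in H$ there is $b\in K$ such that $(h,b)$ fixes $v$. Conjugation
by $(h,b)$ carries $\zeta v$ to $(b\zeta)v$. As $p$ annihilates
$\HH^{2d}(E,R)$, we get $hw=w$. So $w$ is $H$-invariant.

But an $H$-invariant class in $\HH^{2d}(E,R)$ restricts to zero on
$\gen{z}$. Indeed, $\HH^{*}(E,\FF_{p})$ modulo nilpotent elements is a
polynomial ring $\FF_{p}[t_{1},t_{2}]$ on generators of degree $2$. These
can be chosen so that restriction to $\gen{z}$ is given by $t_{2}=0$, and
so that some element of $H$ fixes $t_{2}$ and sends $t_{1}$ to
$t_{1}+t_{2}$. In an invariant form of degree $d$, the coefficient $r$ of
$t_{1}^{d}$ satisfies $dr=0$, as one sees from the coefficient of
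$t_{1}^{d-1}t_{2}$. So $r=0$, and it remains to note that
$\HH^{2d}(\gen{z},R)$ embeds in $\HH^{2d}(\gen{z},\FF_{p})$.

Thus $\res_{\gen{z}}w=0$, which says that $T(v+pL)$ lies in $J(L/pL)$.
This holds for all basis elements $v$. Since $T$ commutes with $B$, and
$J$ is nilpotent modulo $p$, the claim follows.

Now suppose that $\chi_{M}(z,g)>0$. We apply \S\,\ref{sec:order-p} with
$N$ in place of $G$. By Lemma~\ref{lem:mult}, there is a nonzero class
$\alpha$ in $\tH^{0}(\Gamma_{g},M_{g})$. By Lemma~\ref{lem:transfer}, its
transfer $v_{0}\in L/pL$ is nonzero. Both $\zeta$ and $\omega^{d}$ have
nonzero restriction to $\Delta$, so $\zeta-c\omega^{d}$ restricts to zero
on $\Delta$ for some integer $c$ prime to $p$. By
Lemma~\ref{lem:split}(iii), some power $(\zeta-c\omega^{d})^{n}$
annihilates $\alpha$. The transfer is $\HH^{*}(\Gamma,R)$-linear, so
\[ 0=(\zeta-c\omega^{d})^{n}v_{0}=\omega^{dn}\,(T-c)^{n}(v_{0}). \]
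Hence $(T-c)^{n}(v_{0})=0$, which is impossible for nilpotent $T$.
\end{proof}

The reduction to $(*)$ uses the classification of the finite simple
groups, through the following two facts. Let $p\geq 5$, and let $L$ be a
nonabelian finite simple group with Sylow $p$-subgroup $S$.

First, $\mathrm{Out}(L)$ is solvable. Unless $L$ is $\mathrm{PSL}(n,q)$
with $p\mid\gcd(n,q-1)$, or $\mathrm{PSU}(n,q)$ with $p\mid\gcd(n,q+1)$,
the Schur multiplier of $L$ has order prime to $p$ and $\mathrm{Out}(L)$
has cyclic Sylow $p$-subgroups. In the two excluded cases, a perfect
central extension of $L$ by a $p$-group is a quotient of
$\mathrm{SL}(n,q)$ or $\mathrm{SU}(n,q)$, respectively (see
\cite{Atlas}).

Second, suppose that some subgroup $A$ with $1<A<S$ is strongly closed,
that is, contains all elements of $S$ which are $L$-conjugate to elements
of $A$. Then by Flores and Foote \cite[Theorem~1.2]{FlFo:09}, either $S$
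is abelian, or $L\cong\mathrm{PSU}(3,p^{f})$, or $p=5$ and $L$ is one of
$\mathit{Co}_{2}$, $\mathit{Co}_{3}$, $\mathit{HS}$, $\mathit{McL}$, or
$p=11$ and $L\cong J_{4}$. In all cases but the first, $S$ has exponent
$p$. An abelian $\Omega_{1}(S)$ is strongly closed, so we conclude that
$S$ is abelian whenever $\Omega_{1}(S)$ is.

\begin{lemma}\label{lem:structure}
Let $p\geq 5$. Let $K$ be a finite group generated by elements of order
$p$, with a Sylow $p$-subgroup $P$ such that $A=\Omega_{1}(P)$ is
abelian. Then each element $g$ of order $p$ in $K$ has nontrivial image
in some quotient of $K$ satisfying $(*)$.
\end{lemma}
\begin{proof}
We can assume that $\mathrm{O}_{p'}(K)=1$. Note that $K$ is generated by
the conjugates of $A$. Let $L$ be a component of $K$. Its order is
divisible by $p$, its center is a $p$-group, and $P\cap L$ is a Sylow
$p$-subgroup of $L$. Suppose that $L$ is a quotient of $\mathrm{SL}(n,q)$
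or $\mathrm{SU}(n,q)$ as in the two excluded cases. For a field element
$\rho$ of order $p$, the matrix
$\mathrm{diag}(\rho,\rho^{-1},1,\dots,1)$ and the permutation matrix of
the cycle $(1,2,\dots,p)$ have order $p$ and generate a $p$-group. Their
commutator is not scalar, since $n\geq 5$. This contradicts the
commutativity of $A$. By the facts above, $L$ is therefore simple,
$P\cap L$ is abelian, and $\mathrm{Out}(L)$ has cyclic Sylow
$p$-subgroups. As $A$ centralizes $A\cap L\neq 1$, it normalizes $L$.
This holds for every component, so all components are normal in $K$.

Let $K_{0}$ be the product of the components and $Q=\mathrm{O}_{p}(K)$,
so that $Q\times K_{0}$ is the generalized Fitting subgroup of $K$. The
subgroup $A\cap Q=\Omega_{1}(Q)$ is normal in $K$, and $A$ acts trivially
on $A\cap Q$ and on $Q/(A\cap Q)$. Hence so does $K$, and $K$ induces an
abelian group of automorphisms on $Q$. It follows that some term of the
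derived series of $K$ centralizes $Q$ and induces inner automorphisms on
each component. This term lies in
$K_{0}\mathrm{C}_{K}(QK_{0})=K_{0}\mathrm{Z}(Q)$. So $K/K_{0}$ is
solvable.

In a solvable group, for $p\geq 5$, an abelian normal subgroup of a Sylow
$p$-subgroup is contained in $\mathrm{O}_{p',p}$ (Hall--Higman; see
\cite[\S\,6.5]{Gor:68}). Applying this to the image of $A$, we see that
$K/K_{0}$ has a normal $p$-complement $N_{0}/K_{0}$. The image of $A$ is
normal in $K/N_{0}=PN_{0}/N_{0}$, so $K=N_{0}A$, and $K/N_{0}$ is
elementary abelian.

If $g\notin K_{0}$, then $g\notin N_{0}$, and $g$ survives in a quotient
of order $p$. This quotient satisfies $(*)$ with $N=1$. If $g\in K_{0}$,
choose a component $L$ not centralized by $g$, and pass to
$\bar{K}=K/\mathrm{C}_{K}(L)$. The image $N$ of $N_{0}$ contains
$\bar{L}\cong L$ with index prime to $p$, so the image $S$ of $P\cap L$
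is an abelian Sylow $p$-subgroup of $N$. The elementary abelian group
$\bar{K}/N$ is a section of $\mathrm{Out}(L)$, so it has order $1$ or
$p$. It is generated by the image of an element of $A$, and that element
normalizes $P\cap L$ and centralizes $\Omega_{1}(P\cap L)$. Thus
$\bar{K}$ satisfies $(*)$.
\end{proof}

\begin{theorem}\label{thm:B}
Let $G$ be a finite group and $p\geq 5$ a prime. If $\NU{\ZZ G}$ has a
nonabelian subgroup of order $p^{3}$ and exponent $p$, then so has $G$.
\end{theorem}
\begin{proof}
Suppose that $H\leq\NU{\ZZ G}$ and that $H$ does not embed in $G$. Let
$K$ be the normal subgroup of $G$ generated by the elements of order $p$.
The partial augmentations of an element of $H$ vanish outside $K$. So its
image in $\ZZ[G/K]$ has coefficient $1$ at the identity, and is trivial
by the Berman--Higman theorem. Consider $RG$ as a lattice for $H\times K$
under the double action. It is free over $K$, and $H$ acts trivially on
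$(RG)^{K}\cong R[G/K]$. By \eqref{eq:char} and
Proposition~\ref{prop:brauer}(a), the values $\chi_{RG}(z,y)$ are
nonnegative integers, and $\chi_{RG}(z,g)>0$ for some $g\in K$ of order
$p$.

By Lemmas~\ref{lem:omega} and \ref{lem:structure}, there is a normal
subgroup $Y$ of $K$ such that $g\notin Y$ and $K/Y$ satisfies $(*)$. Set
$M=(RG)^{Y}$. This lattice for $H\times K/Y$ is projective over $K/Y$,
and $H$ acts trivially on $M^{K/Y}$. By averaging over cosets, we see
that $\chi_{M}(z,yY)$ is a nonnegative rational number for all $y\in K$,
and that $\chi_{M}(z,gY)>0$. This contradicts Lemma~\ref{lem:vanish}.
\end{proof}

Our arguments do not decide whether Theorem~\ref{thm:B} holds for $p=3$,
or whether its analogue holds for the dihedral group of order $8$. One
obstacle is that for these primes a simple group may have a nonabelian
Sylow $p$-subgroup in which the elements of order $p$ commute. The Ree
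groups ${}^{2}G_{2}(q)$ for $p=3$ and the Suzuki groups for $p=2$ are of
this kind, and a version of Lemma~\ref{lem:vanish} for them would be the
natural next step. We also note that Theorem~\ref{thm:A} concerns
isomorphism types only. It makes no claim that $H$ is conjugate to a
subgroup of $P$ by a unit of $\QQ G$.

\end{document}
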